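\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ram}{\operatorname{Ram}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}

\title{Arithmetic Unique Ergodicity for Flat Vector Bundles at Every Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
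We show that the Hecke eigensections of the spin $p/2$ flat bundles over a compact arithmetic surface equidistribute, with an explicit rate, as soon as the sum of the spin and the eigenvalue tends to infinity. No high-frequency assumption is needed. The proof is unconditional and applies to every quaternion division algebra over a number field.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Rudnick and Sarnak \cite{RS} conjectured that in negative curvature every sequence of high-frequency eigenfunctions equidistributes. This property is called \emph{quantum unique ergodicity} (QUE). It was proved for Hecke eigenfunctions on compact arithmetic surfaces by Lindenstrauss \cite{Li}, and extended by Brooks-Lindenstrauss \cite{BrL} and Shem-Tov-Silberman \cite{SS}.

Following the uniform quantum ergodicity theorem of M. Ma and Q. Ma \cite{MM}, Q. Ma \cite{Ma} considered a series of unitary flat bundles $F_p$ over an arithmetic surface. He proved that their Hecke eigensections equidistribute when the \emph{eigenvalue} tends to infinity, uniformly in the spin $p$. These QUE theorems rest on measure rigidity. They need a large eigenvalue in order to produce invariance under the geodesic flow, and they give no rate.

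A second approach is due to Holowinsky-Soundararajan \cite{HS}. It has recently given a logarithmic rate for Hecke-Maass forms on the modular surface, see Zenz \cite{Ze}, who also reports independent work of Huang and of Thorner. This approach uses Fourier expansions at a cusp, and Nelson \cite{Ne} explains why its analogue on compact quotients falls short.

Neither approach reaches the bundles $F_p$ when $p\to\infty$ and the eigenvalue stays bounded. In that regime there is no invariance under the geodesic flow and no cusp, and the Ramanujan conjecture is not known for the forms involved. In this paper, we prove QUE in the whole range of the two parameters.

\subsection{Main results}

\subsubsection{Geometric and analytic setup}\label{setup}

We keep the setting of \cite{Ma}. Let $D$ be a quaternion algebra over a totally real field $L\neq\mathbb Q$, split at exactly one infinite place. Let $\Gamma$ be a congruence subgroup of its norm one group, and let $\rho\colon\Gamma\to\SU_2$ come from one of the other infinite places. Put
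\[
X=\Gamma\backslash\mathbb H^2,\qquad F_p=\Gamma\backslash\big(\mathbb H^2\times\mathrm{Sym}^p(\mathbb C^2)\big),\qquad \mathscr M=\Gamma\backslash(\mathbb H^2\times\mathbb S^3).
\]
Let $(u_{p,j})_{j\geqslant1}$ be an orthonormal basis of eigensections of the Laplacian of $F_p$, with eigenvalues $\lambda_{p,j}$. As in \cite{Ma}, we assume that each $u_{p,j}$ is an eigensection of the Hecke operators at all primes outside a finite set depending on $\Gamma$.

Elements of $\mathrm{Sym}^p(\mathbb C^2)$ are homogeneous polynomials on $\mathbb S^3\subset\mathbb C^2$. Thus $u_{p,j}$ is a function on $\mathscr M$, and $|u_{p,j}|^2dv_{\mathscr M}$ is a probability measure.

\subsubsection{Arithmetic QUE in the whole range}

For $t\geqslant0$, set
\begin{equation}
\varepsilon(t)=\bigg(\frac{\log\log\log(t+20)}{\log\log(t+20)}\bigg)^{1/2}.
\end{equation}
Lipschitz norms will always include the supremum norm. Our first result is the following, see Theorem \ref{full} for a version with momentum variables.

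\begin{theo}\label{main}
There is $C>0$, depending only on $\Gamma$ and $\rho$, such that for every Lipschitz function $\mathscr A$ on $\mathscr M$ and all $(p,j)$,
\begin{equation}\label{mainest}
\bigg|\int_{\mathscr M}\mathscr A|u_{p,j}|^2dv_{\mathscr M}-\frac1{\mathrm{Vol}(\mathscr M)}\int_{\mathscr M}\mathscr A\,dv_{\mathscr M}\bigg|\leqslant C\|\mathscr A\|_{\Lip}\,\varepsilon(p+\lambda_{p,j}).
\end{equation}
\end{theo}

The main theorem of \cite{Ma}, namely \cite[Theorem 1.2]{Ma}, says that the left hand side tends to zero when $\lambda_{p,j}\to\infty$. Theorem \ref{main} replaces this condition by $p+\lambda_{p,j}\to\infty$ and adds a rate.

The range cannot be enlarged, since $p+\lambda_{p,j}$ lies below a given bound for only finitely many $(p,j)$. In other words, the measures $|u_{p,j}|^2dv_{\mathscr M}$, enumerated in any order, form one convergent sequence. The new range includes the ground states of $F_p$. Indeed, for even $p$, the min-max principle on a disc bounds the first $p+1$ eigenvalues independently of $p$.

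\subsubsection{General quaternion algebras}\label{general}

Now let $L$ be any number field, with ad\`ele ring $\A$, and let $D$ be any quaternion division algebra over $L$. Write $\GG=D^\times$, with center $Z$ and norm one subgroup $\GG^1$, and put
\[
\X=\GG(L)Z(\A)\backslash\GG(\A),\qquad G=\GG^1(L\otimes\R).
\]
We give the compact space $\X$ its invariant probability measure. Fix a Euclidean norm on the Lie algebra $\mathfrak g$ of $G$. The gradient $\nabla$ and the norm $\|\cdot\|_{\Lip}$ refer to right translations by $G$.

The Lie algebra $\mathfrak g\otimes\mathbb C$ is a sum of copies of $\mathfrak{sl}_2(\mathbb C)$, with Casimir elements $\Omega_i$. These act on an irreducible automorphic representation $\pi$ of $\GG(\A)$ by scalars $\Omega_i(\pi)$. We measure the size of $\pi$ by
\[
t(\pi)=1+\max_i|\Omega_i(\pi)|^{1/2}.
\]

\begin{theo}\label{adelic}
Let $K\subset\GG(\A_f)$ be a compact open subgroup and let $B\geqslant1$. There is $C>0$ with the following property. Let $\pi$ be an irreducible automorphic representation of $\GG(\A)$ with unitary central character, and let $\phi\in\pi$ be a smooth $K$-invariant vector with
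\[
\|\phi\|=1,\qquad\|\nabla\phi\|\leqslant B\,t(\pi)^B.
\]
Let $\Psi$ be a $K$-invariant Lipschitz function on $\X$, orthogonal to all the characters $\chi\circ\Nrd$ with $\chi^2=1$. Then
\begin{equation}
\bigg|\int_\X\Psi|\phi|^2\bigg|\leqslant C\|\Psi\|_{\Lip}\,\varepsilon\big(t(\pi)\big).
\end{equation}
\end{theo}

Nothing is assumed about the type of $\pi$ at infinity, about which of its parameters grows, or about its Hecke eigenvalues.

\subsection{Main techniques}

We use no dynamics. We show that a failure of equidistribution would produce an extremely thin scar, and then we exclude such scars.

\subsubsection{Producing a scar}

The Hecke relation at a prime $\wp$ of norm $q_\wp$ is one linear condition on the $q_\wp+2$ values of $\phi$ on a ball of radius one in the Bruhat-Tits tree. We take the product of these balls over a large set $S$ of primes. The conditions cut out a subspace of relative dimension about $e^{-\Lambda}$, where $\Lambda\approx\sum_{\wp\in S}1/q_\wp$.

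We prove that multiplication by $\Psi$, compressed to this subspace, has norm $O(e^{-\Lambda/2})$ away from a very small exceptional subspace. Hence, if $\int\Psi|\phi|^2$ is much larger than $e^{-\Lambda/2}$, then $\phi$ has substantial mass on the exceptional subspace.

The gain from the divergence of $\sum1/q_\wp$ is reminiscent of the sieve in \cite{HS}. The tools in this step are a Gowers box norm, equidistribution of Hecke points as in Clozel-Oh-Ullmo \cite{COU}, and the exponential weights of Combes-Thomas \cite{CT}.

\subsubsection{Excluding the scar}

As in the positive entropy arguments of Bourgain-Lindenstrauss \cite{BL} and Silberman-Venkatesh \cite{SV}, we apply an amplifier to a truncation of $\phi$. The amplifier is that of Iwaniec-Sarnak \cite{IS}. Our truncation $\Xi$ is operator-valued, and we bound its amplified norm by those of its two moduli $|\Xi^*|$ and $|\Xi|$.

The first modulus has almost no one-dimensional spectral component because $t(\pi)$ is large, and the second has almost none because the scar is thin. The remaining spectrum is controlled by a zero density estimate, which allows us to choose $S$ so that no $L$-function with a harmful zero occurs.

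\subsection{Organization of the paper}

In \S\,\ref{S2}, we lift automorphic forms to products of Hecke balls. In \S\,\ref{S3}, we deduce the main results from three propositions. These are proved in \S\,\ref{S4}, \S\,\ref{S5} and \S\,\ref{S6}.

\subsection{Notation}

Positive constants $C,c$ depend at most on $L,D,K,B$ or on $\Gamma,\rho$, and their values may vary. We put $d=\dim G$. A prime of $L$ is denoted by $\wp$, its norm by $q_\wp$ or $q$, and a uniformizer by $\varpi$. The symbol $\mathbb E$ denotes the average over a finite set. For an operator-valued function $Y$ on $\X$, we write $\|Y\|^2=\int_\X\|Y(x)\|_{\HS}^2dx$.

\section{Adelic Quotients and Hecke Balls}\label{S2}

In this section, we set up the objects used in the proof of Theorem \ref{adelic}. In \S\,\ref{spec} and \S\,\ref{hecke}, we recall the spectral decomposition and the Hecke operators. In \S\,\ref{balls} and \S\,\ref{lift}, we lift $\Psi$ and $\phi$ to a product of Hecke balls.

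\subsection{Spectral decomposition}\label{spec}

After shrinking $K$, we have $K=K_{S_0}\times\prod_{\wp\notin S_0}K_\wp$. Here $S_0$ is a finite set of primes, outside of which $D$ splits and $K_\wp=\GL_2(\mathcal O_\wp)$.

For a function $h$ on $\X$, with values in a Hilbert space, put
\[
h^\flat(x)=\int_{\GG^1(L)\backslash\GG^1(\A)}h(yx)\,dy,
\]
where $dy$ is the invariant probability measure. This is the conditional expectation onto the right $\GG^1(\A)$-invariant functions, which are spanned by the characters $\chi\circ\Nrd$ with $\chi^2=1$. It commutes with right translations. The hypothesis on $\Psi$ reads $\Psi^\flat=0$. Since $\X/K\GG^1(\A)$ is finite,
\begin{equation}\label{flatbound}
h^\flat\leqslant C\int_\X h\qquad\text{if $h\geqslant0$ is $K$-invariant.}
\end{equation}

We have an orthogonal decomposition $h=h^\flat+\sum_\tau h_\tau$, where $\tau$ runs over the infinite dimensional irreducible subrepresentations of $L^2(\X)$. Each $\Omega_i$ is a quadratic expression in $\mathfrak g$, so
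\begin{equation}\label{sobolev}
\sum_\tau t(\tau)^2\|h_\tau\|^2\leqslant C\big(\|h\|^2+\|\nabla h\|^2\big).
\end{equation}
We identify $\tau$ with its Jacquet-Langlands transfer \cite{JL}, a cuspidal representation of $\GL_2(\A)$ with trivial central character.

\subsection{Hecke operators}\label{hecke}

For $\wp\notin S_0$, let $\mathcal S_\wp$ be a set of $q+1$ representatives of $K_\wp\,\mathrm{diag}(\varpi,1)K_\wp/K_\wp$. On $K_\wp$-invariant functions, define
\[
T_\wp h(x)=q^{-1/2}\sum_{b\in\mathcal S_\wp}h(xb),\qquad Z_\wp h(x)=h(x\varpi),\qquad T'_\wp=T_\wp^2-Z_\wp.
\]
The sum over the sphere of radius two in the tree is $qT_\wp^2-(q+1)Z_\wp$. In particular, $T_\wp$ and $T'_\wp$ are combinations of right translations with nonnegative coefficients, of total mass $O(q)$.

We write $a_\pi(\wp)$ for the eigenvalue of $T_\wp$ on $\pi$. By Gelbart-Jacquet \cite{GJ}, we have $|a_\tau(\wp)|\leqslant2q^{1/4}$. Therefore
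\begin{equation}\label{gap}
\|T_\wp h\|\leqslant2q^{1/4}\|h\|\qquad\text{if $h\in L^2(\X)$ is $K_\wp$-invariant and $h^\flat=0$.}
\end{equation}

\subsection{Hecke balls}\label{balls}

Let $S$ be a finite set of primes disjoint from $S_0$. Put
\[
\B_\wp=\{1\}\cup\mathcal S_\wp,\qquad\B=\prod_{\wp\in S}\B_\wp\subset\GG(\A_f),\qquad V=\ell^2(\B)=\bigotimes_{\wp\in S}\ell^2(\B_\wp),
\]
and let $(\delta_b)_{b\in\B}$ be the standard basis of $V$. Let $J_\wp$ be the orthogonal projection which averages over the coordinate $\wp$, and set
\[
E=\prod_{\wp\in S}(1-J_\wp),\qquad\Lambda=\sum_{\wp\in S}\frac1{q_\wp+2}.
\]

The group $K_\wp$ permutes the cosets $bK_\wp$, $b\in\B_\wp$. It fixes the center $1$, and acts on $\mathcal S_\wp$ as on the projective line over the residue field. This gives a permutation representation $\sigma$ of $\prod_{\wp\in S}K_\wp$ on $V$, which commutes with $E$. Let $K(S)\subset K$ be obtained by replacing each $K_\wp$, $\wp\in S$, by its principal congruence subgroup of level $\wp$. These subgroups act trivially on $V$.

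From now on, $\Psi$ is real and $K$-invariant, with $\Psi^\flat=0$ and $\|\Psi\|_{\Lip}\leqslant1$. Define self-adjoint contractions of $V$ by
\[
M(x)\delta_b=\Psi(xb)\delta_b,\qquad H(x)=EM(x)E.
\]
They are $K(S)$-invariant functions of $x\in\X$, and
\begin{equation}\label{equiv}
H(xk)=\sigma(k)^{-1}H(x)\sigma(k)\qquad\text{for }k\in\textstyle\prod_{\wp\in S}K_\wp.
\end{equation}

\subsection{Lifting an automorphic form}\label{lift}

Let $0<\theta<1$. Choose a smooth $\eta\geqslant0$ on $G$, supported in $\{\exp\xi:|\xi|\leqslant\theta\}$, such that
\begin{equation}\label{bump}
\|\eta\|_2=1,\qquad\|\eta\|_\infty\leqslant C\theta^{-d/2},\qquad\|\eta(\exp(\xi)\,\cdot)-\eta\|_2\leqslant C|\xi|/\theta.
\end{equation}
For $b\in\B$, put $c_b=\prod_{\wp\in S}c_\wp(b_\wp)$, where
\[
c_\wp(b_\wp)=\frac1{(q+1+q|a_\pi(\wp)|^2)^{1/2}}\cdot\begin{cases}1,&b_\wp\in\mathcal S_\wp,\\-q^{1/2}a_\pi(\wp),&b_\wp=1.\end{cases}
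\]
Thus $\sum_b|c_b|^2=1$. We define an operator $\Phi(x)\colon V\to L^2(G)$ by
\begin{equation}\label{Phi}
\big(\Phi(x)\delta_b\big)(g)=c_b\,\eta(g)\,\phi(xgb).
\end{equation}
Then $\|\Phi\|=1$, and each matrix entry of $\Phi$ is a $K(S)$-invariant vector of $\pi$.

The relation $T_\wp\phi=a_\pi(\wp)\phi$ says exactly that $\Phi J_\wp=0$. Hence $\Phi=\Phi E$, and a change of variables gives
\begin{equation}\label{signal}
\int_\X\Tr[\Phi H\Phi^*]=\int_\X\Tr[\Phi M\Phi^*]=\int_G\eta(g)^2\int_\X\Psi(xg^{-1})|\phi(x)|^2\,dx\,dg.
\end{equation}
The right hand side differs from $\int_\X\Psi|\phi|^2$ by at most $\theta$.

\section{Arithmetic QUE in the Whole Range}\label{S3}

In this section, we prove the main results. In \S\,\ref{three}, we state the three propositions on which they rest. In \S\,\ref{pfadelic}, we deduce Theorem \ref{adelic}. In \S\,\ref{bundles}, we return to flat bundles. In \S\,\ref{related}, we comment on the scope of the results.

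\subsection{Three propositions}\label{three}

Theorem \ref{adelic} is trivial when $t(\pi)$ is bounded, so we assume that $t=t(\pi)$ is large. Put $\ell=\log\log t$ and
\begin{equation}\label{param}
P_0=\ell^{56(d+1)},\qquad P_1=e^{\ell/2},\qquad R=e^{4\ell},\qquad Q=e^{\ell^3}.
\end{equation}
Let $\mathcal P$ be the set of primes with $P_0<q_\wp\leqslant P_1$.

Fix $W\in C_c^\infty(1,2)$ with $W\geqslant0$ and $\int W=1$, and set
\[
w_\wp=\frac{\log q_\wp}QW\Big(\frac{q_\wp}Q\Big),\qquad A^+=\sum_\wp w_\wp(T_\wp+T'_\wp).
\]
The primes which occur here lie outside $S_0\cup\mathcal P$, and $\sum_\wp w_\wp\to1$ by the prime ideal theorem. The eigenvalue of $A^+$ on $\tau$ is
\begin{equation}\label{Atau}
A^+(\tau)=\sum_\wp w_\wp\big(a_\tau(\wp)+a_\tau(\wp)^2-1\big).
\end{equation}

\begin{prop}\label{primes}
There is a set $S\subset\mathcal P$ with
\begin{equation}\label{Lambda}
\Lambda=\log\ell-\log\log\ell+O(1)
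\end{equation}
such that every infinite dimensional $\tau\subset L^2(\X)$ with a nonzero $K(S)$-invariant vector satisfies
\begin{equation}\label{Abound}
|A^+(\tau)|\leqslant C\min\big\{P_1+\log t(\tau),\ P_1t(\tau)/R\big\}.
\end{equation}
\end{prop}

We fix such a set $S$, and take
\[
\theta=15e^{-\Lambda/2},\qquad\text{so that}\qquad c\,\varepsilon(t)\leqslant\theta\leqslant C\varepsilon(t).
\]
Let $\E(x)$ be the spectral projection of $H(x)$ on $\{u\in\R:|u|\geqslant\theta\}$. Its range is the exceptional subspace, and the next result says that it is thin.

\begin{prop}\label{thin}
For every $x\in\X$, we have $\|\E^\flat(x)\|_{\op}\leqslant e^{-\ell^4}$.
\end{prop}

Fix $f_0\in C_c^\infty(-2,2)$ with $0\leqslant f_0\leqslant1$ and $f_0=1$ on $[-1,1]$. We put $f(u)=1-f_0(u/\theta)$ and truncate $\Phi$ by
\[
\Xi(x)=\Phi(x)f\big(H(x)\big).
\]

\begin{prop}\label{noscar}
We have $0\leqslant\langle\Xi,\Phi\rangle\leqslant C/\log t$.
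\end{prop}

\subsection{Proof of Theorem \ref{adelic}}\label{pfadelic}

By linearity, we may normalize $\Psi$ as in \S\,\ref{balls}. For $|u|\leqslant1$, we have $|u|\leqslant2\theta+f(u)$. Therefore
\[
\bigg|\int_\X\Tr[\Phi H\Phi^*]\bigg|\leqslant2\theta+\int_\X\Tr[\Phi f(H)\Phi^*]=2\theta+\langle\Xi,\Phi\rangle.
\]
By \eqref{signal} and Proposition \ref{noscar},
\[
\bigg|\int_\X\Psi|\phi|^2\bigg|\leqslant3\theta+\frac C{\log t}\leqslant C\varepsilon(t).\eqno\qed
\]

\subsection{Flat vector bundles}\label{bundles}

We return to \S\,\ref{setup}, where $G=\SL_2(\R)\times\SU_2^{[L:\mathbb Q]-1}$. Put $\widehat{\mathscr M}=\Gamma\backslash(\SL_2(\R)\times\mathbb S^3)$.

\begin{theo}\label{full}
Let $s$ be a function of norm one on $\widehat{\mathscr M}$, obtained by applying to $u_{p,j}$ an element of the enveloping algebra of $\mathfrak{sl}_2$. Assume that its $\mathrm{SO}_2$-weights have absolute value at most $\lambda_{p,j}+3$. Then \eqref{mainest} holds with $(\widehat{\mathscr M},s)$ in place of $(\mathscr M,u_{p,j})$.
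\end{theo}

Taking for $s$ a multiple of $u_{p,j}$ gives Theorem \ref{main}. The microlocal lifts of \cite[\S\,4.2]{Ma} also satisfy the hypothesis.

We identify $\mathbb S^3$ with the factor $\SU_2$ attached to $\rho$, and view $s$ as a function on $\Gamma\backslash G$. We may assume that $p+\lambda_{p,j}>0$. The Hecke operators of \cite{Ma} are those of $\GG^1$, so we first pass to $\GG$.

\begin{lemma}\label{extend}
There is a compact open subgroup $K\subset\GG(\A_f)$, depending only on $\Gamma$, such that $s$ is the restriction to $G$ of a $K$-invariant vector $\phi$ in an irreducible automorphic representation $\pi$ with unitary central character. The functions $\phi$ and $s$ have the same Casimir eigenvalues, and $\|\phi\|\leqslant C\|s\|$, $\|\nabla\phi\|\leqslant C\|\nabla s\|$.
\end{lemma}

\begin{proof}
Choose an order $\mathcal O\subset D$ and an ideal $\mathfrak n$ such that $\Gamma$ contains the norm one elements of $\mathcal O$ congruent to $1$ modulo $\mathfrak n$. Let $U$ be the group of totally positive units of $L$ congruent to $1$ modulo $\mathfrak n$. By Chevalley's theorem \cite{Ch}, every subgroup of finite index in $\mathcal O_L^\times$ contains a congruence subgroup. So there is an ideal $\mathfrak m\subset\mathfrak n$ such that every unit congruent to $1$ modulo $\mathfrak m$ lies in $U^2$.

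Let $K_0\subset\widehat{\mathcal O}^\times$ be the principal congruence subgroup of level $\mathfrak m$. If $\gamma\in\GG(L)\cap K_0$, then $\Nrd\gamma=e^2$ with $e\in U$, and $\gamma/e\in\Gamma$. Let $Z_\infty^+$ be the group of totally positive scalars at infinity. It follows that
\[
\tilde s(\gamma zgk)=s(g),\qquad\gamma\in\GG(L),\ z\in Z_\infty^+,\ g\in G,\ k\in K_0,
\]
is well defined. We extend $\tilde s$ by zero to $\GG(\A)$. By strong approximation, $\GG(L)Z_\infty^+GK_0$ is stable under $\GG^1(\A)$. Hence, for almost all $\wp$, the function $\tilde s$ is an eigenfunction of the Hecke operator of $\mathrm{diag}(\varpi,\varpi^{-1})$, which is $qT_\wp^2Z_\wp^{-1}-(q+1)$.

Decompose $\tilde s=\sum_i\phi_i$ with $0\neq\phi_i\in\pi_i$, where the $\pi_i$ are distinct irreducible automorphic representations. They are infinite dimensional, since some Casimir eigenvalue of $s$ is nonzero. Their adjoint lifts have the same Satake parameters at almost all primes. By Ramakrishnan \cite[Theorem 4.1.2]{Ra}, this implies that $\pi_i=\pi_1\otimes\chi_i$ for Hecke characters $\chi_i$.

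The central characters of the $\pi_i$ lie in a finite group depending only on $K_0$, and so do the $\chi_i^2$. Moreover $\chi_i$ is unramified wherever $D$ splits and $K_0$ is maximal. Thus the $\chi_i$ lie in a finite set $\mathcal C$ independent of $s$. By multiplicity one,
\[
\phi=\sum_i\phi_i\cdot(\chi_i\circ\Nrd)^{-1}
\]
belongs to $\pi=\pi_1$. It restricts to $s$ on $G$, and it is fixed by the common kernel $K\subset K_0$ of the $\chi\circ\Nrd$, $\chi\in\mathcal C$. The sum has at most $|\mathcal C|$ terms, and the construction commutes with $\mathfrak g$. This gives the remaining assertions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{full}]
We may assume that $\mathscr A$ has mean zero, and we pull it back to $\Gamma'\backslash G$, where $\Gamma'=\GG^1(L)\cap K\subset\Gamma$. The natural map $\iota\colon\Gamma'\backslash G\to\X/K$ is a finite $G$-equivariant covering of an open and closed orbit. Averaging $\mathscr A$ over its fibres and extending by zero, we obtain $\Psi$ with $\|\Psi\|_{\Lip}\leqslant C\|\mathscr A\|_{\Lip}$ and
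\[
\int_\X\Psi h=\int_{\Gamma'\backslash G}\mathscr A\cdot(h\circ\iota)\qquad\text{for all $K$-invariant }h.
\]
Taking $h=\chi\circ\Nrd$ shows that $\Psi^\flat=0$. Taking $h=|\phi|^2$ gives the integral to be estimated, up to a fixed constant. Since $\phi$ restricts to $s$, we also have $c\leqslant\|\phi\|\leqslant C$.

Up to normalization, the Casimir eigenvalues of $s$ are $\lambda_{p,j}$, $p(p+2)$ and $0$. Hence $t(\pi)$ is comparable to $1+p+\lambda_{p,j}^{1/2}$. The hypothesis on the weights gives $\|\nabla s\|\leqslant C(1+p+\lambda_{p,j})\leqslant Ct(\pi)^2$. So Theorem \ref{adelic} applies to $\phi/\|\phi\|$, and $\varepsilon(t(\pi))\leqslant C\varepsilon(p+\lambda_{p,j})$.
\end{proof}

\subsection{More related results}\label{related}

In \cite[\S\,3.4]{Ma}, QUE is predicted on arithmetic quotients of a product of noncompact and compact factors, provided that the eigenvalue grows in a noncompact factor. For quaternionic lattices, Theorem \ref{adelic} shows that growth in any factor is enough. This also complements \cite{SS}, where the growth takes place in a hyperbolic factor.

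Although the range in Theorem \ref{main} is optimal, the rate surely is not. A power saving is expected, and we do not prove one. Our method loses because the dimension of $V$ must stay below a power of $t$, which confines $S$ to primes of norm $O(\log t)$. We also keep the level fixed and, unlike \cite{BrL}, we use Hecke operators at many primes.

\section{Thinness of the Exceptional Subspace}\label{S4}

In this section, we prove Proposition \ref{thin}. In \S\,\ref{mix}, we establish a mixing estimate for two primes. In \S\,\ref{powers}, we deduce a bound for high powers of $H(x)$. In \S\,\ref{pfthin}, we average this bound.

\subsection{Mixing at two primes}\label{mix}

\begin{lemma}\label{mixing}
For all $x\in\X$ and $\wp,\wp'\in S$, possibly equal,
\[
\|J_\wp M(x)J_{\wp'}\|_{\op}\leqslant CP_0^{-1/(8(d+1))}=C\ell^{-7}.
\]
\end{lemma}

\begin{proof}
The operator is block diagonal with respect to the coordinates other than $\wp,\wp'$. Fixing these coordinates amounts to translating $x$, so we may ignore them. Put $I_\wp h(x)=\mathbb E_{b\in\B_\wp}h(xb)$. By \eqref{gap}, for $K_\wp$-invariant $h$,
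\begin{equation}\label{Igap}
\|I_\wp h\|\leqslant\|h^\flat\|+Cq_\wp^{-1/4}\|h\|.
\end{equation}
We shall bound the norm by $\Theta(x)^{1/4}$, where $\Theta\geqslant0$ is $K$-invariant and
\begin{equation}\label{Theta}
\|\Theta\|_{\Lip}\leqslant C,\qquad\int_\X\Theta\leqslant CP_0^{-1/2}.
\end{equation}
This suffices. Indeed, if $\Theta(x)=a$, then $\Theta\geqslant a/2$ on a set of measure at least $ca^d$, by compactness of $\X$. So $a^{d+1}\leqslant CP_0^{-1/2}$.

If $\wp=\wp'$, the norm is $|I_\wp\Psi(x)|$. We take $\Theta=(I_\wp\Psi)^4$, and \eqref{Theta} follows from \eqref{Igap}.

If $\wp\neq\wp'$, the norm is that of the matrix
\[
\big(|\B_\wp||\B_{\wp'}|\big)^{-1/2}\big(\Psi(xbb'')\big)_{b\in\B_\wp,\ b''\in\B_{\wp'}}.
\]
The fourth power of its Schatten $4$-norm is
\[
\Theta(x)=\mathbb E_{b,b'\in\B_\wp}\big|I_{\wp'}h_{b,b'}(x)\big|^2,\qquad h_{b,b'}(x)=\Psi(xb)\Psi(xb').
\]
This function is $K$-invariant, since $K$ only permutes the rows and the columns, and $\|\Theta\|_{\Lip}\leqslant C$. By \eqref{Igap},
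\[
\int_\X\Theta\leqslant Cq_{\wp'}^{-1/2}+2\,\mathbb E_{b,b'}\|h_{b,b'}^\flat\|^2.
\]

The function $h_{b,b'}$ is invariant under the factors of $K$ away from $\wp$, and under $bK_\wp b^{-1}\cap b'K_\wp b'^{-1}$. The latter group contains the units of a split torus, so its determinant is $\mathcal O_\wp^\times$. Hence $h^\flat_{b,b'}$ involves only the boundedly many $K$-invariant characters $\chi\circ\Nrd$. For each of them,
\[
\big|\langle h_{b,b'},\chi\circ\Nrd\rangle\big|=\big|\big\langle\Psi(\,\cdot\,b'^{-1}b),\Psi\cdot(\chi\circ\Nrd)\big\rangle\big|.
\]
Both $\Psi$ and $\Psi\cdot(\chi\circ\Nrd)$ are $K_\wp$-invariant. So, if $b\neq b'$, we may replace the translation by $b'^{-1}b$ with the average over a sphere of radius one or two. By \eqref{gap}, the result is $O(q_\wp^{-1/4})$. The pairs with $b=b'$ have proportion $1/(q_\wp+2)$. This proves \eqref{Theta}.
\end{proof}

\subsection{High powers}\label{powers}

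The next lemma is pure linear algebra. It exploits the fact that, starting from $\delta_b$, each application of $E$ changes only about $\Lambda$ coordinates.

\begin{lemma}\label{sparse}
Let $M$ be a diagonal contraction of $V$ with $\|J_\wp MJ_{\wp'}\|_{\op}\leqslant\beta$ for all $\wp,\wp'\in S$. Let $m\geqslant1$ be an integer and put $r=5m\Lambda$. Assume that
\begin{equation}\label{hyp}
\Lambda\geqslant4,\qquad r\leqslant P_0,\qquad r(\beta+2P_0^{-1/2})\leqslant e^{-\Lambda/2}.
\end{equation}
Then for every $b\in\B$,
\[
\|(EME)^m\delta_b\|\leqslant2\big(5e^{-\Lambda/2}\big)^m.
\]
\end{lemma}

\begin{proof}
Fix $b$, and write $n_\wp=q_\wp+2$. Let $N_\wp$ be multiplication by the indicator of $\{b'\in\B:b'_\wp\neq b_\wp\}$. Put $N=\sum_\wp N_\wp$, and let $N_{\leqslant r}$ be the spectral projection of $N$ on $[0,r]$.

Let $e_\wp\in\ell^2(\B_\wp)$ be the normalized indicator of $\B_\wp\setminus\{b_\wp\}$. Let $J'_\wp$ be the projection onto $e_\wp$ in the coordinate $\wp$, and put $E'=\prod_\wp(1-J'_\wp)$. Both $M$ and $J'_\wp$ commute with all the $N_{\wp'}$, and $J'_\wp\leqslant N_\wp$.

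We split
\[
\ell^2(\B_\wp)=U_\wp\oplus U_\wp^\perp,\qquad U_\wp=\mathrm{span}(\delta_{b_\wp},e_\wp).
\]
On $U_\wp^\perp$, the operators $1-J_\wp$, $1-J'_\wp$ and $N_\wp$ are the identity. On $U_\wp$, they are the projections onto
\begin{equation}\label{plane}
v_\wp=(1-n_\wp^{-1})^{1/2}\delta_{b_\wp}-n_\wp^{-1/2}e_\wp,\qquad\delta_{b_\wp},\qquad e_\wp,
\end{equation}
respectively. We now make three estimates.

\emph{First}, \eqref{plane} gives $\|J_\wp-J'_\wp\|_{\op}=n_\wp^{-1/2}$, so $\|J'_\wp MJ'_{\wp'}\|_{\op}\leqslant\beta+2P_0^{-1/2}$. Consider the joint eigenspace on which $N_\wp=1$ exactly for $\wp\in S'$, where $|S'|\leqslant r$. On it, $1-E'$ is a sum of $|S'|$ mutually orthogonal projections, each dominated by some $J'_\wp$. By \eqref{hyp},
\begin{equation}\label{one}
\|N_{\leqslant r}(1-E')M(1-E')\|_{\op}\leqslant r(\beta+2P_0^{-1/2})\leqslant e^{-\Lambda/2}.
\end{equation}

\emph{Second}, $V$ is the orthogonal sum, over $S'\subset S$, of the spaces $\bigotimes_{\wp\in S'}U_\wp^\perp\otimes\bigotimes_{\wp\notin S'}U_\wp$. These are preserved by $E$, $E'$ and $N$. On such a space, the range of $E'E$ lies in $\{N=|S'|\}$, and the norm of $E'E$ is $\prod_{\wp\notin S'}(1-n_\wp^{-1})^{1/2}$. Therefore
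\begin{equation}\label{two}
\|N_{\leqslant r}E'E\|_{\op}\leqslant e^{-(\Lambda-r/P_0)/2}\leqslant e^{(1-\Lambda)/2}.
\end{equation}
Write $M=E'M+(1-E')ME'+(1-E')M(1-E')$. Since $N_{\leqslant r}$ commutes with $M$ and $E'$, we get from \eqref{one} and \eqref{two}
\begin{equation}\label{contract}
\|EN_{\leqslant r}ME\|_{\op}\leqslant(2e^{1/2}+1)e^{-\Lambda/2}\leqslant\theta_0,\qquad\theta_0=5e^{-\Lambda/2}<1.
\end{equation}

\emph{Third}, on $U_\wp$ the operator $e^{N_\wp}(1-J_\wp)e^{-N_\wp}$ has norm
\[
\|e^{N_\wp}v_\wp\|\,\|e^{-N_\wp}v_\wp\|=\Big(1+\frac{e^2-1}{n_\wp}\Big)^{1/2}\Big(1-\frac{1-e^{-2}}{n_\wp}\Big)^{1/2}\leqslant e^{3/n_\wp}.
\]
Hence $\|e^NEe^{-N}\|_{\op}\leqslant e^{3\Lambda}$. Put $y_i=(EM)^iE\delta_b$. Since $N\delta_b=0$ and $M$ commutes with $N$, we have $\|e^Ny_i\|\leqslant e^{3\Lambda(i+1)}$. For $i<m$, this gives
\begin{equation}\label{tail}
\|(1-N_{\leqslant r})y_i\|\leqslant e^{3\Lambda m-r}=e^{-2\Lambda m}.
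\end{equation}

Finally, $y_{i+1}=EN_{\leqslant r}MEy_i+EM(1-N_{\leqslant r})y_i$. By \eqref{contract} and \eqref{tail}, we have $\|y_{i+1}\|\leqslant\theta_0\|y_i\|+e^{-2\Lambda m}$ for $i<m$. Thus
\[
\|(EME)^m\delta_b\|=\|y_m\|\leqslant\theta_0^m+me^{-2\Lambda m}\leqslant2\theta_0^m.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{thin}}\label{pfthin}

Take $m=\lceil\ell^4\rceil$. By \eqref{Lambda}, we have $4\leqslant\Lambda\leqslant\log\ell$ and $r\leqslant\ell^5$ for large $\ell$. By Lemma \ref{mixing}, the conditions \eqref{hyp} hold for $M=M(x)$ and $\beta=C\ell^{-7}$. Since $\theta=3\theta_0$, Lemma \ref{sparse} gives
\[
\|\E(x)\delta_b\|\leqslant\theta^{-m}\|H(x)^m\delta_b\|\leqslant2\cdot3^{-m}
\]
for all $x$ and $b$. Averaging in $x$, we obtain
\begin{equation}\label{diag}
\langle\E^\flat(x)\delta_b,\delta_b\rangle\leqslant4\cdot9^{-m}.
\end{equation}

We have $0\leqslant\E^\flat(x)\leqslant E$. The function $\E^\flat$ is right invariant under $\GG^1(\A)$. So, by \eqref{equiv}, $\E^\flat(x)$ commutes with the action of $\prod_{\wp\in S}\SL_2(\mathcal O_\wp)$.

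The functions of sum zero on $\B_\wp$ form the sum of the trivial representation and the Steinberg representation, which consists of the functions of sum zero on $\mathcal S_\wp$. Therefore the range of $E$ is multiplicity free, and $\E^\flat(x)$ is a scalar on each of its irreducible summands.

Given such a summand, choose $b_\wp=1$ at its trivial factors and $b_\wp\in\mathcal S_\wp$ at its Steinberg factors. The projection of $\delta_b$ onto the summand has squared norm at least $\prod_{\wp\in S}(1-\frac1{q_\wp+1})\geqslant e^{-2\Lambda}$. By \eqref{diag}, the scalar is at most $4e^{2\Lambda}9^{-m}\leqslant e^{-\ell^4}$.\qed

\section{Choice of the Primes}\label{S5}

In this section, we prove Proposition \ref{primes}. In \S\,\ref{Lfun}, we state the results on $L$-functions that we use. In \S\,\ref{pfprimes}, we construct $S$.

\subsection{Zeros of $L$-functions}\label{Lfun}

Let $\mathfrak F$ be the set of nontrivial cuspidal representations $\Pi$ of $\GL_n(\A)$, $n\leqslant3$, whose central character has order at most two. Their $L$-functions are entire. Let $\mathfrak C(\Pi)\geqslant3$ be the analytic conductor, and let $N_\Pi(\alpha,T)$ count the zeros $\varrho$ of $L(s,\Pi)$ with $\mathrm{Re}\,\varrho\geqslant\alpha$ and $|\mathrm{Im}\,\varrho|\leqslant T$. We use three known facts.

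\begin{itemize}
\item[{[D]}] For $\mathfrak C,T\geqslant3$ and $1/2\leqslant\alpha\leqslant1$,
\[
\sum_{\Pi\in\mathfrak F,\ \mathfrak C(\Pi)\leqslant\mathfrak C}N_\Pi(\alpha,T)\leqslant C(\mathfrak CT)^{C(1-\alpha)}.
\]
This is the log-free zero density estimate of Thorner-Zaman \cite{TZ}, see also \cite{BTZ}.

\item[{[Z]}] If $n=2$ or $3$, then $L(s,\Pi)\neq0$ for
\[
\mathrm{Re}\,s\geqslant1-\frac c{\log\big(\mathfrak C(\Pi)(|\mathrm{Im}\,s|+3)\big)}.
\]
This is the standard zero-free region, with the exceptional zero excluded by Hoffstein-Ramakrishnan \cite{HR} and Banks \cite{Ba}, see also \cite[Proposition 1.1]{TZh}. The same holds, with a smaller $c$, for the finitely many quadratic characters unramified outside $S_0$.

\item[{[P]}] The Satake parameters of $\Pi$ at $\wp$ are at most $q_\wp^{2/5}$ in modulus, and the trivial zeros of $L(s,\Pi)$ have real part at most $2/5$, see \cite{LRS,MS}.
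\end{itemize}

Let $a_\Pi(\wp)$ be the sum of the Satake parameters and $\widetilde W$ the Mellin transform of $W$. The explicit formula \cite[\S\,5.5]{IK} gives
\[
\sum_\wp w_\wp a_\Pi(\wp)=-\sum_{0<\mathrm{Re}\,\varrho<1}\widetilde W(\varrho)Q^{\varrho-1}+O\big(Q^{-1/20}\log\mathfrak C(\Pi)\big),
\]
where the higher prime powers and the trivial zeros are estimated by [P]. There are $O(\log(\mathfrak C(\Pi)(|u|+3)))$ zeros with $|\mathrm{Im}\,\varrho-u|\leqslant1$, and $\widetilde W$ decays rapidly in vertical strips. Put $\alpha_0=1-4/\ell^2$, so that $Q^{\alpha_0-1}=1/R$. We obtain
\begin{equation}\label{explicit}
\bigg|\sum_\wp w_\wp a_\Pi(\wp)\bigg|\leqslant\begin{cases}C\log\mathfrak C(\Pi)&\text{in all cases},\\CR^{-1}\log\mathfrak C(\Pi)&\text{if }N_\Pi(\alpha_0,R)=0.\end{cases}
\end{equation}

\subsection{Proof of Proposition \ref{primes}}\label{pfprimes}

Let $S\subset\mathcal P$ be arbitrary for the moment, and let $\tau$ have a nonzero $K(S)$-invariant vector. By \cite{GJ}, the adjoint lift $\Ad\tau$ is either cuspidal on $\GL_3$, or the isobaric sum of a nontrivial quadratic character and a cuspidal representation of $\GL_2$ with that central character, or the sum of three nontrivial quadratic characters. Also $a_{\Ad\tau}(\wp)=a_\tau(\wp)^2-1$ at unramified primes. By \eqref{Atau}, $A^+(\tau)$ is therefore the sum of $\sum_\wp w_\wp a_\Pi(\wp)$ over at most four $\Pi\in\mathfrak F$, namely $\tau$ and the cuspidal constituents of $\Ad\tau$.

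Let $\Ram\Pi$ be the set of primes outside $S_0$ at which $\Pi$ ramifies. For the above $\Pi$, we have $\Ram\Pi\subset S$. The conductor exponents of $\tau$ are at most $2$ on $S$ and bounded on $S_0$, so those of $\Pi$ are bounded as well. Hence
\begin{equation}\label{cond}
\log\mathfrak C(\Pi)\leqslant C\Big(1+\log t(\tau)+\sum_{\wp\in\Ram\Pi}\log q_\wp\Big)\leqslant C\big(P_1+\log t(\tau)\big).
\end{equation}
By \eqref{explicit}, this proves the first bound in \eqref{Abound}. When $t(\tau)>R$, the first bound implies the second. When $t(\tau)\leqslant R$, \eqref{cond} gives a constant $C_1$, independent of $S$, with
\begin{equation}\label{small}
\log\mathfrak C(\Pi)\leqslant C_1\ell\,(1+|\Ram\Pi|).
\end{equation}

Call $\Pi\in\mathfrak F$ \emph{bad} if $\Ram\Pi\subset\mathcal P$, \eqref{small} holds, and $N_\Pi(\alpha_0,R)>0$. By \eqref{explicit} and \eqref{cond}, it remains to find $S$ satisfying \eqref{Lambda} which contains $\Ram\Pi$ for no bad $\Pi$.

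If \eqref{small} holds and $\Ram\Pi$ is empty, then [Z] excludes zeros with $\mathrm{Re}\,\varrho\geqslant1-c/\ell$ and $|\mathrm{Im}\,\varrho|\leqslant R$. Since $\alpha_0>1-c/\ell$, every bad $\Pi$ has $\Ram\Pi\neq\emptyset$. By [D], for every $r\geqslant0$,
\begin{equation}\label{count}
\big|\{\Pi\text{ bad}:|\Ram\Pi|\leqslant r\}\big|\leqslant Ce^{C(1+r)/\ell}.
\end{equation}
In particular, only $O(1)$ bad $\Pi$ have $|\Ram\Pi|\leqslant\ell$. We delete from $\mathcal P$ one ramified prime for each of them.

We then delete each remaining prime independently with probability $\ell^{-1/2}$, and let $S$ be what is left. By \eqref{count}, the probability that $S$ contains $\Ram\Pi$ for some bad $\Pi$ is at most
\[
\sum_{r>\ell}Ce^{C(1+r)/\ell}e^{-r/\sqrt\ell}=o(1).
\]
By Mertens' theorem for $L$,
\[
\sum_{\wp\in\mathcal P}\frac1{q_\wp+2}=\log\log P_1-\log\log P_0+O(1)=\log\ell-\log\log\ell+O(1).
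\]
The expected contribution of the deleted primes to this sum is $O(\ell^{-1/2}\log\ell)$. By Markov's inequality, some outcome $S$ has both required properties.\qed

\section{Absence of Thin Scars}\label{S6}

In this section, we prove Proposition \ref{noscar}. In \S\,\ref{decay}, we record the way in which the size of $\pi$ enters. In \S\,\ref{moduli}, we study the two moduli of $\Xi$. In \S\,\ref{amplify}, we apply the amplifier.

\subsection{Local decay}\label{decay}

\begin{lemma}\label{local}
If $h\in L^2(G)$ is supported in $\{\exp\xi:|\xi|\leqslant1\}$, then
\[
\|\pi(h)\|_{\op}\leqslant Ct^{-1/2}\|h\|_2.
\]
\end{lemma}

\begin{proof}
Choose a factor $G_v$ of $G$ at which the maximum defining $t$ is attained. The restriction of $\pi$ to $G_v$ is a direct sum of irreducible unitary representations with the same Casimir eigenvalues. We integrate over the other factors by the Cauchy-Schwarz inequality. It then suffices to treat one such representation of $G_v$, and $h\in L^2(G_v)$ supported in a fixed compact set.

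For $\SU_2$, and for the discrete series of $\SL_2(\R)$, the claim follows from Schur orthogonality, since the formal degree is at least $ct$.

As $t$ is large, the only other case is a unitary principal series $\sigma_{n,\nu}$ of $\SL_2(\R)$ or $\SL_2(\mathbb C)$. Here $n$ is the discrete parameter, $\nu\in\R$, and $|n|+|\nu|$ is comparable to $t$. In the compact picture, $\sigma_{n,\nu}(g)$ is $\sigma_{n,0}(g)$ followed by multiplication by $e^{i\nu\beta_g}$, where the real function $\beta_g$ is uniformly bounded for $g$ in our compact set. Let $\psi$ be a fixed Schwartz function whose Fourier transform equals $1$ on a large enough interval. Then
\[
\sigma_{n,\nu}(h)=\int_\R\psi(\nu-\nu')\,\sigma_{n,\nu'}(h)\,d\nu'.
\]

For $|\nu'-\nu|\leqslant ct$ with $c$ small, the Plancherel density at $(n,\nu')$ is at least a constant times $t$, see \cite[Chapter II]{Kn}. By the Plancherel formula and the Cauchy-Schwarz inequality, this range contributes at most $Ct^{-1/2}\|h\|_2$. In the complementary range, we use $\|\sigma_{n,\nu'}(h)\|_{\op}\leqslant\|h\|_1\leqslant C\|h\|_2$ and the decay of $\psi$.
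\end{proof}

\subsection{The two moduli}\label{moduli}

Put
\[
Y_1=|\Xi^*|=(\Xi\Xi^*)^{1/2},\qquad Y_2=|\Xi|=(\Xi^*\Xi)^{1/2}.
\]
These act on $L^2(G)$ and on $V$ respectively. The function $\Xi$ is $K(S)$-invariant and transforms under $Z(\A)$ by the unitary central character of $\pi$. Hence $Y_1$ and $Y_2$ are $K(S)$-invariant functions on $\X$, and $\|Y_1\|=\|Y_2\|=\|\Xi\|\leqslant1$.

\begin{lemma}\label{Y}
We have
\begin{align}
\|Y_1^\flat\|&\leqslant t^{-1/5},&\|\nabla Y_1\|&\leqslant Ct^B,\label{Y1}\\
\|Y_2^\flat\|&\leqslant e^{-\ell^4/2},&\|\nabla Y_2\|&\leqslant C\ell.\label{Y2}
\end{align}
\end{lemma}

\begin{proof}
Let $v\in L^2(G)$ be a unit vector. By \eqref{Phi},
\[
\|Y_1(x)v\|^2=\|\Xi(x)^*v\|^2\leqslant\|\Phi(x)^*v\|^2=\sum_b|c_b|^2\big|\big(\pi(\eta\bar v)\phi\big)(xb)\big|^2.
\]
The function $|\pi(\eta\bar v)\phi|^2$ is $K$-invariant. By Jensen's inequality, \eqref{flatbound}, Lemma \ref{local} and \eqref{bump},
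\[
\|Y_1^\flat(x)v\|^2\leqslant C\|\pi(\eta\bar v)\phi\|^2\leqslant Ct^{-1}\theta^{-d}.
\]
The rank of $Y_1(x)$ is at most $\dim V\leqslant e^{CP_1}$, where $P_1=(\log t)^{1/2}$. Therefore
\[
\|Y_1^\flat\|^2=\int_\X\Tr[Y_1Y_1^\flat]\leqslant Ct^{-1/2}\theta^{-d/2}\int_\X\Tr Y_1\leqslant Ct^{-1/2}\theta^{-d/2}(\dim V)^{1/2}\leqslant t^{-2/5}.
\]

Next, $f(H)=f(H)\E$, so $Y_2=\E Y_2$. It follows that $\|Y_2^\flat\|^2=\langle Y_2,\E Y_2^\flat\rangle\leqslant\|\E Y_2^\flat\|$. By Proposition \ref{thin},
\[
\|\E Y_2^\flat\|^2=\int_\X\Tr\big[\E\,(Y_2^\flat)^2\big]=\int_\X\Tr\big[\E^\flat(Y_2^\flat)^2\big]\leqslant e^{-\ell^4}\|Y_2^\flat\|^2.
\]
This gives the bound for $Y_2^\flat$.

For the gradients, we use the inequality of Araki-Yamagami \cite{AY},
\begin{equation}\label{AYineq}
\big\||\Xi_1|-|\Xi_2|\big\|_{\HS}\leqslant\sqrt2\,\|\Xi_1-\Xi_2\|_{\HS},
\end{equation}
valid for any two Hilbert-Schmidt operators. Let $g_0=\exp\xi$ with $|\xi|\leqslant1$. We have $\|H(xg_0)-H(x)\|_{\op}\leqslant|\xi|$. Writing $f_0$ as a Fourier integral, we get
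\begin{equation}\label{fH}
\|f(H(xg_0))-f(H(x))\|_{\op}\leqslant C|\xi|/\theta\leqslant C\ell|\xi|.
\end{equation}
Since $\eta$ is supported in a fixed compact set, \eqref{Phi} gives
\[
\|\Phi(\,\cdot\,g_0)-\Phi\|\leqslant C|\xi|\,\|\nabla\phi\|\leqslant Ct^B|\xi|.
\]
Together with \eqref{fH} and \eqref{AYineq}, this yields $\|Y_1(\,\cdot\,g_0)-Y_1\|\leqslant Ct^B|\xi|$, and hence the bound for $\nabla Y_1$.

For $Y_2$, we can move the translation onto $\eta$. Let $U$ be the unitary operator $(Uv)(g)=v(g_0^{-1}g)$ on $L^2(G)$. Then
\[
\big(U\Phi(xg_0)\delta_b\big)(g)=c_b\,\eta(g_0^{-1}g)\,\phi(xgb).
\]
By \eqref{bump}, we get $\|U\Phi(\,\cdot\,g_0)-\Phi\|\leqslant C\ell|\xi|$. Since $|U\Xi|=|\Xi|$, \eqref{fH} and \eqref{AYineq} give $\|Y_2(\,\cdot\,g_0)-Y_2\|\leqslant C\ell|\xi|$.
\end{proof}

\subsection{Proof of Proposition \ref{noscar}}\label{amplify}

Let $\omega$ be the central character of $\pi$. The eigenvalues of $T_\wp$ and $T'_\wp$ on $\pi$ are $a_\pi(\wp)$ and $a_\pi(\wp)^2-\omega(\varpi)$, and the sum of their moduli is at least $1$. So we can choose complex numbers $\zeta_\wp,\zeta'_\wp$ of modulus one such that
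\[
A=\sum_\wp w_\wp\big(\zeta_\wp T_\wp+\zeta'_\wp T'_\wp\big)
\]
has a real eigenvalue $A(\pi)\geqslant\sum_\wp w_\wp\geqslant1/2$ on $\pi$. The entries of $\Phi$ lie in $\pi$, so $\langle A\Xi,\Phi\rangle=A(\pi)\langle\Xi,\Phi\rangle$. Since $f\geqslant0$ and $\|\Phi\|=1$, we obtain
\begin{equation}\label{lower}
0\leqslant\langle\Xi,\Phi\rangle\leqslant2\|A\Xi\|.
\end{equation}

For any two Hilbert-Schmidt operators, we have the standard inequality
\begin{equation}\label{CS}
\big|\Tr[\Xi_2^*\Xi_1]\big|^2\leqslant\Tr\big[|\Xi_1^*||\Xi_2^*|\big]\,\Tr\big[|\Xi_1||\Xi_2|\big].
\end{equation}
Indeed, take singular value decompositions $\Xi_1=\sum_is_iu_iv_i^*$ and $\Xi_2=\sum_ks'_ku'_kv_k'^*$. Then $|\Tr[\Xi_2^*\Xi_1]|\leqslant\sum_{i,k}s_is'_k|\langle u_i,u'_k\rangle||\langle v_i,v'_k\rangle|$, and the Cauchy-Schwarz inequality gives \eqref{CS}.

By \S\,\ref{hecke}, we can write $A\Xi(x)=\sum_ga(g)\Xi(xg)$ and $A^+Y_i(x)=\sum_ga^+(g)Y_i(xg)$ as finite sums with $|a|\leqslant a^+$. We expand the square, apply \eqref{CS} to each term, and use the Cauchy-Schwarz inequality once more. This gives
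\begin{equation}\label{product}
\begin{split}
\|A\Xi\|^2&\leqslant\sum_{g,g'}a^+(g)a^+(g')\int_\X\prod_{i=1}^2\Tr\big[Y_i(xg)Y_i(xg')\big]^{1/2}dx\\
&\leqslant\|A^+Y_1\|\,\|A^+Y_2\|.
\end{split}
\end{equation}

The operator $A^+$ has total mass $O(Q)$. By the spectral decomposition,
\[
\|A^+Y_i\|\leqslant CQ\|Y_i^\flat\|+\bigg(\sum_\tau|A^+(\tau)|^2\|(Y_i)_\tau\|^2\bigg)^{1/2}.
\]
Only representations with a nonzero $K(S)$-invariant vector occur, so Proposition \ref{primes} applies.

For $Y_1$, we use the first bound in \eqref{Abound}, together with $\log t(\tau)\leqslant B\log t+t(\tau)t^{-B}$. By \eqref{sobolev} and \eqref{Y1},
\[
\|A^+Y_1\|\leqslant CQt^{-1/5}+C\log t+Ct^{-B}\big(1+\|\nabla Y_1\|\big)\leqslant C\log t.
\]
For $Y_2$, we use the second bound in \eqref{Abound}. By \eqref{sobolev}, \eqref{Y2} and \eqref{param},
\[
\|A^+Y_2\|\leqslant CQe^{-\ell^4/2}+CP_1R^{-1}\big(1+\|\nabla Y_2\|\big)\leqslant Ce^{-3\ell}=C(\log t)^{-3}.
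\]
Inserting these two bounds in \eqref{product} gives $\|A\Xi\|\leqslant C/\log t$. By \eqref{lower}, the proposition follows.\qed

\end{document}
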